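\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}

\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}
\newtheorem{corIntro}[thmIntro]{Corollary}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{pbm}[lma]{Problem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cpct}{\mathcal{K}}
\newcommand{\ca}{$C^*$-algebra}
\newcommand{\andSep}{\quad\text{and}\quad}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\Id}{Id}

\title{Weak pure infiniteness and Hausdorff spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
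\subjclass[2020]{Primary 46L05; Secondary 46L35, 46L85, 54F45}

\begin{document}

\begin{abstract}
We show that a separable, weakly purely infinite \ca{} is purely infinite if its simple ideal-quotients are exact, or if they fall into countably many stable isomorphism classes, or if no locally closed subset of its primitive ideal space is a strongly infinite-dimensional compactum.
This answers a question of Kirchberg and R{\o}rdam for three classes that reach beyond exact \ca{s}.

The general question remains open, but we reduce it to the Hausdorff case:
if there is a counterexample, then there is one that is a unital, continuous field of simple \ca{s}.

We also prove that a \ca{} is weakly purely infinite if and only if it is traceless and has $m$-comparison for some $m$.
\end{abstract}

\maketitle

%==========================================================================================
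\section{Introduction}

Let $A$ be a \ca.
A positive element $a\in A$ is \emph{properly infinite} if $a\oplus a$ is Cuntz subequivalent to $a$.
By \cite[Theorem~4.16]{KR00}, $A$ is \emph{purely infinite} exactly when all its positive elements have this property (we allow $a=0$).
One calls $A$ \emph{weakly purely infinite} if there is a single $n\geq 1$ such that the $n$-fold direct sum $a\oplus\cdots\oplus a$ is properly infinite for all $a\in A_+$.

Kirchberg and R{\o}rdam introduced weak and strong pure infiniteness in their study of $\mathcal{O}_\infty$-absorption, and they asked whether both notions agree with pure infiniteness;
see \cite[Question~9.5]{KR02} and \cite[Problem~LXXII]{STW25}.
A recent preprint of OpenAI, \cite{OAI26}, proves that purely infinite \ca{s} are strongly purely infinite, and that weakly purely infinite, \emph{exact} \ca{s} are purely infinite.
What is left of the question is the passage from weak to ordinary pure infiniteness without exactness.

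We do not settle this implication for all \ca{s}.
We show that any failure of it can be found in a continuous field of simple \ca{s}, and that both the base space and the family of fibers of this field have to be very large.

\begin{thmIntro}[\ref{prp:main}]
\label{thmA}
Let $A$ be a separable, weakly purely infinite \ca{} that is not purely infinite.
Then some hereditary sub-\ca{} of $A$ has a unital quotient $B$ with the following properties:
\begin{enumerate}
\item
$\Prim(B)$ is Hausdorff;
\item
$B$ contains full, positive elements $b_1,b_2$ with $1\not\precsim b_1\oplus b_2$, and in particular $B$ is not purely infinite;
\item
$\Prim(B)$ is strongly infinite-dimensional;
\item
every separable MF-algebra embeds into some simple quotient of $B$.
\end{enumerate}
\end{thmIntro}

This gives a positive answer under hypotheses that involve only the simple ideal-quotients (that is, the simple ideals of quotients), or only the Hausdorff subsets of the primitive ideal space.

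\begin{corIntro}[\ref{prp:criteria}]
\label{corB}
A separable, weakly purely infinite \ca{} $A$ is purely infinite as soon as one of the following holds:
\begin{enumerate}
\item
every simple ideal-quotient of $A$ is exact;
\item
up to stable isomorphism, $A$ has at most countably many simple ideal-quotients;
\item
no locally closed, compact, Hausdorff subset of $\Prim(A)$ is strongly infinite-dimensional;
\item
$A$ has $1$-comparison.
\end{enumerate}
\end{corIntro}

By \cite[Theorem~1.1]{OAI26}, $A$ is then strongly purely infinite.
In~(2), nothing is assumed about the simple algebras themselves.
For instance, the result applies to continuous fields whose fibers are all isomorphic to one arbitrary simple \ca{}, over any base space.

\begin{corIntro}[\ref{prp:reduction}]
If every separable, unital, weakly purely infinite \ca{} with Hausdorff primitive ideal space is purely infinite, then every weakly purely infinite \ca{} is purely infinite.
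\end{corIntro}

The proofs use a result about the Cuntz semigroup of an arbitrary \ca.
It says that comparison with a fixed multiple of one element implies comparison with a sum of unrelated elements.
The terminology is recalled in Paragraph~\ref{pgr:Cu}.

\begin{thmIntro}[\ref{prp:comparison}, \ref{prp:wpiComparison}]
\label{thmD}
For a \ca{} $A$, the following are equivalent:
\begin{enumerate}
\item
there is $n$ such that $\widehat{x}\leq\widehat{y}$ implies $x\leq ny$, for all $x,y\in\Cu(A)$;
\item
$A$ has $m$-comparison for some $m$.
\end{enumerate}
Hence, $A$ is weakly purely infinite if and only if it is traceless and has $m$-comparison for some $m$.
\end{thmIntro}

Condition~(1) is a form of the bounded comparison amplitude studied in \cite{APRT24}, and it is known to follow from~(2).
Our contribution is the converse.

\medskip

Let us compare Corollary~\ref{corB} with earlier work.
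Kirchberg and R{\o}rdam, \cite{KR02}, answered their question for \ca{s} that are simple, of real rank zero, or approximately divisible.
Blanchard and Kirchberg, \cite{BK04}, treated primitive ideal spaces that are Hausdorff and finite-dimensional.
Elliott and Rouzbehani, \cite{ER23}, treated those with a basis of compact, open sets;
see also \cite{NTV26}.
For separable \ca{s}, both topological results are special cases of~(3), and the exact case, \cite[Theorem~1.2]{OAI26}, is a special case of~(1).
Hypothesis~(1) is strictly weaker than exactness;
see Remark~\ref{rmk:nonexact}.

\subsection*{Methods}

We call a sequence $(h_i)_i$ in a unital \ca{} \emph{essential} if, for every choice of contractions $c_i$, the equations $h_i=c_i$ hold simultaneously in some nonzero quotient.
This is modeled on the essential maps to the Hilbert cube of classical dimension theory.
In Section~\ref{sec:essential}, we show that a counterexample produces an essential sequence.
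The outline of this step is taken from the exact case in \cite{OAI26}:
perturbations that avoid cancellation in all quotients lead to a halving property, and halving is then iterated.
Because of Theorem~\ref{thmD}, our halves need not be equivalent, and a maximum principle suffices to construct them.

The main step is in Section~\ref{sec:Hausdorff}.
We may impose infinitely many of the equations $h_i=c_i$ and still keep an essential sequence in the quotient.
We use this freedom to make the norm functions on the primitive ideal space continuous.
Quasicentral approximate units yield an asymptotically central sequence whose terms have almost the same norm function as a given element.
In general, this sequence does not converge.
Weak pure infiniteness allows us to find equations that force it to converge, and the limit is central.

Once the primitive ideal space is Hausdorff, we can pass to limits of solutions, which gives the remaining parts of Theorem~\ref{thmA}.
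The idea of testing against all matrix contractions, used for part~(4), also comes from \cite{OAI26}.

\subsection*{Notation}
Ideals are closed and two-sided.
We write $\Id(a)$ for the ideal generated by $a\in A$, and we call $a$ \emph{full} if $\Id(a)=A$.
We write $\widetilde{A}$ for the algebra obtained by adjoining a new unit, $\spec(a)$ for the spectrum of $a$, and $\Cpct$ for the compact operators on $\ell^2(\NN)$.
A nonzero, unital \ca{} is \emph{properly infinite} if it contains two (equivalently, infinitely many) isometries with orthogonal ranges.

%==========================================================================================
\section{Comparison with sums}
\label{sec:comparison}

In this section, we prove Theorem~\ref{thmD}.
Two elements in a Cuntz semigroup need not have a large common lower bound.
The point is that two sufficiently long sums do;
see Lemma~\ref{prp:lowerBound}.

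\begin{pgr}
\label{pgr:Cu}
For positive elements $a,b$ in a \ca{} $A$, one writes $a\precsim b$ if $a=\lim_k r_k^*br_k$ for some $r_k\in A$.
The \emph{Cuntz semigroup} $\Cu(A)$ consists of the classes $[a]$ of positive elements in $A\otimes\Cpct$ under the induced equivalence relation, with the order given by $\precsim$ and the addition given by direct sums.
Increasing sequences in $\Cu(A)$ have suprema, and we set $\infty x:=\sup_k kx$.
One writes $x'\ll x$ if every increasing sequence with supremum above $x$ has a term above $x'$.
We have $[a]=\sup_{\varepsilon>0}[(a-\varepsilon)_+]$, and $x'\ll[a]$ if and only if $x'\leq[(a-\varepsilon)_+]$ for some $\varepsilon>0$.

For arbitrary $c\in A\otimes\Cpct$, we set $[c]:=[c^*c]=[cc^*]$.
We will use the following standard facts, for which we refer to \cite[Section~2]{KR00}, \cite[Lemma~2.2]{KR02} and \cite{APT18}.
\begin{enumerate}
\item[(C1)]
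We have $[cd]\leq[c]$, $[cd]\leq[d]$ and $[c+d]\leq[c]+[d]$.
The last inequality is an equality if $c$ and $d$ are positive and orthogonal.
\item[(C2)]
If $a,b$ are positive and $\|a-b\|<\varepsilon$, then $(a-\varepsilon)_+\precsim b$.
\item[(C3)]
If $a,b_1,\ldots,b_n\in A_+$ satisfy $[a]\leq\sum_k[b_k]$, and if $\varepsilon>0$, then there are $v_k\in\overline{b_kA}$ with $(a-\varepsilon)_+=\sum_k v_k^*v_k$.
\item[(C4)]
For $a,b\in A_+$, we have $a\in\Id(b)$ if and only if $[a]\leq\infty[b]$.
\end{enumerate}

A \emph{functional} is a map $\lambda\colon\Cu(A)\to[0,\infty]$ that preserves zero, addition, order and suprema of increasing sequences.
We set $\widehat{x}(\lambda):=\lambda(x)$, and we call $A$ \emph{traceless} if all functionals take values in $\{0,\infty\}$.

One writes $x<_s y$ if $(k+1)x\leq ky$ for some $k$.
Following \cite[Definition~2.8]{OPR12}, $A$ has \emph{$m$-comparison} if $x\leq y_0+\cdots+y_m$ whenever $x<_s y_j$ for $j=0,\ldots,m$.
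\end{pgr}

The norm estimate in the next proof is an operator-valued form of the classical bound for bilinear character sums (Lindsey's lemma).

\begin{lma}
\label{prp:lowerBound}
Let $A$ be a \ca, let $p$ be a prime, and set $q:=p^8$.
Let $x'\ll x$ in $\Cu(A)$, and let $y_1,\ldots,y_q,z_1,\ldots,z_q\in\Cu(A)$ satisfy $x\leq py_i$ and $x\leq pz_j$ for all $i$ and $j$.
Then there exists $w\in\Cu(A)$ such that
\[
w\leq\sum_i y_i, \quad
w\leq\sum_j z_j, \andSep
x'\leq q^2w.
\]
\end{lma}
\begin{proof}
We may assume that $A$ is stable.
Set $F:=\ZZ/p\ZZ$.
We let the indices $i=(i_1,i_2)$ and $j=(j_1,j_2)$ run through $F^4\times F^4$, which has $q$ elements, and we set
\[
k(i,j):=i_1\cdot j_1\in F, \andSep
l(i,j):=i_2\cdot j_2\in F,
\]
where the dot denotes the standard bilinear form on $F^4$.

Choose $a,b_i,c_j\in A_+$ representing $x,y_i,z_j$, and choose $\varepsilon>0$ such that $f:=(a-2\varepsilon)_+$ satisfies $x'\leq[f]$.
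Set $a_1:=\min\{a/\varepsilon,2\}$ and $e:=(a_1-1)_+$.
Then $[a_1]=x$, and $e$ is a positive contraction with $ef=f$.
By~(C3), there are $u_{ik}\in\overline{b_iA}$ and $v_{jl}\in\overline{c_jA}$, for $k,l\in F$, such that
\[
e=\sum_{k\in F}u_{ik}^*u_{ik}=\sum_{l\in F}v_{jl}^*v_{jl}
\]
for all $i$ and $j$.
Define $T\in M_q(A)$ by
\[
T_{ij}:=u_{i,k(i,j)}v_{j,l(i,j)}^*,
\]
and set $w:=[T]$.
Since $TT^*$ lies in the hereditary sub-\ca{} generated by $\bigoplus_i b_i$, we have $w\leq\sum_i y_i$.
Using $T^*T$, we similarly get $w\leq\sum_j z_j$.

Set $P_{ik}:=u_{ik}^*u_{ik}$ and $Q_{jl}:=v_{jl}^*v_{jl}$, and consider
\[
S
:= \frac{p^2}{q^2}\sum_{i,j}u_{i,k(i,j)}^*T_{ij}v_{j,l(i,j)}
= \frac{p^2}{q^2}\sum_{i,j}P_{i,k(i,j)}Q_{j,l(i,j)}.
\]
By~(C1), we have $[S]\leq q^2w$.

\emph{Claim: We have $\|S-e^2\|<1$.}
Let $\zeta$ be a primitive $p$-th root of unity.
For $\alpha,\beta\in F$, set
\[
P_i^{(\alpha)}:=\sum_k\zeta^{-\alpha k}P_{ik}, \andSep
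Q_j^{(\beta)}:=\sum_l\zeta^{-\beta l}Q_{jl}.
\]
These are contractions, since the columns $(u_{ik})_k$ and $(v_{jl})_l$ are contractive.
By Fourier inversion, we have $S=\sum_{\alpha,\beta}S_{\alpha\beta}$ with
\[
S_{\alpha\beta}:=\frac{1}{q^2}\sum_{i,j}\zeta^{\alpha k(i,j)+\beta l(i,j)}P_i^{(\alpha)}Q_j^{(\beta)}.
\]
Note that $S_{00}=e^2$.
The scalar matrix $W_\alpha:=(\zeta^{\alpha\,r\cdot s})_{r,s\in F^4}$ has norm $p^4$ if $\alpha=0$.
If $\alpha\neq 0$, then its rows are orthogonal, and it has norm $p^2$.
Now $q^2S_{\alpha\beta}$ is the product of the row $(P_i^{(\alpha)})_i$, the matrix $W_\alpha\otimes W_\beta$, and the column $(Q_j^{(\beta)})_j$.
The row and the column have norm at most $q^{1/2}$.
For $(\alpha,\beta)\neq(0,0)$, we therefore get $\|S_{\alpha\beta}\|\leq p^6/q=p^{-2}$.
There are $p^2-1$ such pairs, which proves the claim.

Thus, $1+S-e^2$ is invertible in $\widetilde{A}$.
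Since $(1+S-e^2)f=Sf$, we obtain
\[
x'\leq[f]\leq[S]\leq q^2w. \qedhere
\]
\end{proof}

\begin{thm}
\label{prp:comparison}
For a \ca{} $A$, the following are equivalent:
\begin{enumerate}
\item
there is $n$ such that $\widehat{x}\leq\widehat{y}$ implies $x\leq ny$, for all $x,y\in\Cu(A)$;
\item
$A$ has $m$-comparison for some $m$.
\end{enumerate}
\end{thm}
\begin{proof}
Assume~(2), and let $\widehat{x}\leq\widehat{y}$.
By \cite[Theorem~5.2.18]{APT18}, if $\widehat{x}\leq\gamma\widehat{z}$ for some $\gamma\in(0,1)$, then $x'<_s z$ for all $x'\ll x$.
Taking $z=2y$, we get $x'\leq 2(m+1)y$ for all $x'\ll x$, and so $x\leq 2(m+1)y$.

Conversely, assume~(1).
Choose a prime $p\geq n$, and set $q:=p^8$ and $M_k:=(2q^3)^k$.

\emph{Claim: Let $k\geq 0$, let $x'\ll x$, and let $y_1,\ldots,y_{M_k}$ satisfy $\widehat{x}\leq\widehat{y_j}$ for all $j$.
Then there exists $w$ with $2^kw\leq\sum_j y_j$ and $\widehat{x'}\leq\widehat{w}$.}

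For $k=0$, take $w=y_1$.
Assume that the claim holds for $k$, and let $x',x$ and $y_1,\ldots,y_{M_{k+1}}$ be given.
Choose $x''$ with $x'\ll x''\ll x$.
Divide the $y_j$ into $2q^3$ groups of size $M_k$.
Applying the claim to each group, we obtain $z_1,\ldots,z_{2q^3}$ with
\[
2^k\sum_g z_g\leq\sum_j y_j, \andSep
\widehat{x''}\leq\widehat{z_g} \ \text{ for all } g.
\]
By~(1), we have $x''\leq pz_g$ for all $g$.
Divide the $z_g$ into $q^2$ batches of size $2q$.
For the $r$-th batch, Lemma~\ref{prp:lowerBound} gives $w_r$ such that $x'\leq q^2w_r$ and such that $2w_r$ is below the sum of the batch.
Set $w:=\sum_r w_r$.
Then $2^{k+1}w\leq\sum_j y_j$.
Each of the $q^2$ summands satisfies $q^{-2}\widehat{x'}\leq\widehat{w_r}$, and so $\widehat{x'}\leq\widehat{w}$.
This proves the claim.

Fix $k$ with $2^k\geq n$, and set $m:=M_k-1$.
Assume that $x<_s y_j$ for $j=0,\ldots,m$.
Then $\widehat{x}\leq\widehat{y_j}$ for all $j$.
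Given $x'\ll x$, the element $w$ from the claim satisfies
\[
x'\leq nw\leq 2^kw\leq y_0+\cdots+y_m.
\]
It follows that $x\leq y_0+\cdots+y_m$.
\end{proof}

\begin{pgr}
\label{pgr:wpi}
Weak pure infiniteness passes to hereditary sub-\ca{s} and to quotients, and a simple, weakly purely infinite \ca{} is purely infinite;
see \cite[Section~4]{KR02}.
Further, $A$ is weakly purely infinite if and only if there is $n$ such that
\begin{equation}
\label{eq:wpi}
\infty x=nx \quad\text{for all } x\in\Cu(A).
\end{equation}
Indeed, assume that $\infty[a]=n_0[a]$ for all $a\in A_+$, and let $x'\ll x$ in $\Cu(A)$.
Choose a positive matrix $c$ over $A$ with $x'\ll[c]\leq x$.
The sum $a$ of its diagonal entries satisfies $[c]\leq\infty[a]=n_0[a]$.
Using~(C3), we find $d\in M_{n_0}(A)_+$ with $x'\leq[d]\leq x$.
The sum $b$ of the diagonal entries of $d$ satisfies $[d]\leq\infty[b]$ and $[b]\leq n_0[d]$.
Hence, $\infty x'\leq n_0[b]\leq n_0^2x$, and \eqref{eq:wpi} holds with $n=n_0^2$.
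The converse is clear.
\end{pgr}

\begin{cor}
\label{prp:wpiComparison}
A \ca{} $A$ is weakly purely infinite if and only if it is traceless and has $m$-comparison for some $m$.
In this case, if $x,y_0,\ldots,y_m\in\Cu(A)$ satisfy $x\leq\infty y_j$ for all $j$, then $\infty x\leq y_0+\cdots+y_m$.
\end{cor}
\begin{proof}
Assume \eqref{eq:wpi}.
Then $nx=2nx$ for all $x$, so $A$ is traceless.
Let $\widehat{x}\leq\widehat{y}$.
Using the functional that is $0$ on the elements below $\infty y$ and $\infty$ elsewhere, we get $x\leq\infty y=ny$.
By Theorem~\ref{prp:comparison}, $A$ has $m$-comparison for some $m$.
If $x\leq\infty y_j$, then $(n+1)\infty x\leq ny_j$ and so $\infty x<_s y_j$, which gives the last statement.

Conversely, if $A$ is traceless, then $\widehat{\infty x}=\widehat{x}$ for all $x$.
If $A$ also has $m$-comparison, then \eqref{eq:wpi} follows from Theorem~\ref{prp:comparison}.
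\end{proof}

%==========================================================================================
\section{Essential sequences}
\label{sec:essential}

In this section, we turn the failure of pure infiniteness into a solvability property for systems of equations;
see Proposition~\ref{prp:existsEssential}.

\begin{dfn}
A sequence $(h_i)_{i\in\NN}$ in a unital \ca{} $E$ is \emph{essential} if, for every sequence $(c_i)_{i\in\NN}$ of contractions in $E$, the elements $h_i-c_i$ generate a proper ideal of $E$.
\end{dfn}

We start with a version of the maximum principle for subharmonic functions.
Given a separable \ca{} $D$, choose a dense sequence $(u_i)_{i\geq 1}$ in the unitary group of $\widetilde{D}$, and define $\Phi\colon D\to D$ by
\[
\Phi(d):=\sum_{i=1}^\infty 2^{-i}u_i^*du_i.
\]
We extend irreducible representations of $D$ to unital representations of $\widetilde{D}$.

\begin{lma}
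\label{prp:maximum}
Let $D$ be a separable \ca, let $f\in D_+$, and let $\pi$ be an irreducible representation of $D$ with $0\neq\pi(f)\leq\pi(\Phi(f))$.
Then $D$ has a simple, unital quotient in which the image of $f$ is a nonzero multiple of the unit.
\end{lma}
\begin{proof}
Set $\theta:=\|\pi(f)\|$, and choose a state $\varphi$ on $\widetilde{D}$ that factors through $\pi$ and satisfies $\varphi(f)=\theta$.
We have $\varphi(u_i^*fu_i)\leq\theta$ for all $i$, and $\varphi(\Phi(f))\geq\theta$.
Hence, $\varphi(u_i^*(\theta-f)u_i)=0$ for all $i$.
Let $(\sigma,\xi)$ be the GNS-representation of $\varphi$.
The operator $\theta-\sigma(f)$ is positive and vanishes on the vectors $\sigma(u_i)\xi$, which span a dense subspace.
Thus, $\sigma(f)=\theta 1$.
It follows that $\sigma(D)$ is unital, and any of its simple quotients is as desired.
\end{proof}

\begin{lma}
\label{prp:nonscalar}
Let $D$ be a separable, weakly purely infinite \ca.
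Assume that the full elements are dense in every unital, properly infinite quotient of $D$.
Then the self-adjoint elements that are nonscalar in every simple, unital quotient of $D$ are dense in the self-adjoint part of $D$.
\end{lma}
\begin{proof}
Let $((v_j,w_j))_j$ be a dense sequence in $\widetilde{D}\times\widetilde{D}$.
Let $I_j$ be the smallest ideal of $\widetilde{D}$ modulo which the elements
\[
v_j^*v_j-1, \quad w_j^*w_j-1, \andSep v_j^*w_j
\]
have norm at most $\tfrac14$.
Set $E_j:=\widetilde{D}/I_j$, and discard the indices with $E_j=0$.
Over $E_j$, the row $R=(v_j,w_j)$ satisfies $\|R^*R-1_2\|\leq\tfrac12$.
The entries $s_j,s_j'$ of $R(R^*R)^{-1/2}$ are therefore isometries with orthogonal ranges.
In particular, $E_j$ has no characters, which implies that the map $\rho_j\colon D\to E_j$ is surjective.

Let $G_j$ be the set of self-adjoint $d\in D$ for which $s_j^*\rho_j(d)s_j'$ is full in $E_j$.
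It is open in the self-adjoint part of $D$, since $E_j$ is unital.
It is also dense.
Indeed, given a self-adjoint $d$, there are arbitrarily small $c\in E_j$ such that $s_j^*\rho_j(d)s_j'+c$ is full, and we can add to $d$ a self-adjoint lift of $s_jc(s_j')^*+s_j'c^*s_j^*$ of the same norm.
By Baire's theorem, $\bigcap_j G_j$ is dense.

A simple, unital quotient of $D$ is purely infinite, and so it contains two isometries with orthogonal ranges.
Approximating lifts of these by some $(v_j,w_j)$, we see that it is a quotient of $E_j$.
For $d\in G_j$, the image of $s_j^*\rho_j(d)s_j'$ in this quotient is nonzero, and hence the image of $d$ is not a scalar.
\end{proof}

\begin{lma}
\label{prp:halving}
Let $D$ be as in Lemma~\ref{prp:nonscalar}, let $b\in D$ be strictly positive, and let $\varepsilon>0$.
Then there are orthogonal $b_1,b_2\in D_+$ with $(b-2\varepsilon)_+\in\Id(b_1)\cap\Id(b_2)$.
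\end{lma}
\begin{proof}
Choose a self-adjoint $d\in D$ with $\|b-d\|<\varepsilon$ that is nonscalar in every simple, unital quotient of $D$.
Set
\[
f:=d_+, \andSep k:=f-\Phi(f).
\]

Let $\pi$ be an irreducible representation of $D$ with $\|\pi(b)\|>\varepsilon$.
Then $\pi(f)\neq 0$.
If we had $\pi(k_+)=0$, then Lemma~\ref{prp:maximum} would give a simple, unital quotient in which $f$ is a nonzero scalar, and then $d$ would be scalar there as well.
Thus, $\pi(k_+)\neq 0$.
This shows that $(b-\varepsilon)_+\in\Id(k_+)$.
Since $[(b-2\varepsilon)_+]\ll[(b-\varepsilon)_+]$, there is $\eta>0$ such that $(b-2\varepsilon)_+\in\Id((k-\eta)_+)$.
Set
\[
b_1:=(k-\eta)_+, \andSep
b_2:=(\eta-k)_+b(\eta-k)_+.
\]
These are orthogonal elements of $D_+$, and it remains to see that $b_2$ is full.

Assume that $\pi(b_2)=0$ for an irreducible representation $\pi$.
Since $\pi(b)$ is injective, we get $\pi((\eta-k)_+)=0$, that is, $\pi(f)\geq\pi(\Phi(f))+\eta$.
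With $\mu:=\min\spec(\pi(f))$, we have $\pi(\Phi(f))\geq\mu$ and thus $\pi(f)\geq\mu+\eta$, which is impossible.
\end{proof}

\begin{prp}
\label{prp:existsEssential}
Let $A$ be a separable, weakly purely infinite \ca{} that is not purely infinite.
Then some hereditary sub-\ca{} of $A$ has a unital, properly infinite quotient that contains an essential sequence.
\end{prp}
\begin{proof}
We first show that some hereditary sub-\ca{} has a unital, properly infinite quotient $E$ whose full elements are not dense.
Assume the contrary, so that Lemma~\ref{prp:halving} applies to $\overline{bAb}$ for every $b\in A_+$.

\emph{Claim: Let $k\geq 0$, $b\in A_+$ and $x'\ll[b]$.
Then there are $y_0,\ldots,y_k\in\Cu(A)$ with $y_0+\cdots+y_k\leq[b]$ and $x'\leq\infty y_j$ for all $j$.}

This is clear for $k=0$.
Assume that it holds for $k$, and let $x'\ll[b]$.
Choose $\varepsilon>0$ with $x'\ll[(b-2\varepsilon)_+]$, and let $b_1,b_2\in\overline{bAb}$ be given by Lemma~\ref{prp:halving}.
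Then $[b_1]+[b_2]\leq[b]$, and $x'\ll\infty[b_j]$ for $j=1,2$.
Choose $z\ll[b_2]$ with $x'\leq\infty z$.
Applying the claim to $z\ll[b_2]$ gives $y_0,\ldots,y_k$, and we set $y_{k+1}:=[b_1]$.
This proves the claim.

Take $k=m$ as in Corollary~\ref{prp:wpiComparison}.
We obtain $2x'\leq[b]$ for all $b\in A_+$ and all $x'\ll[b]$.
Hence, every positive element of $A$ is properly infinite, a contradiction.

Thus, $E$ exists.
Choose $h\in E$ outside the closure of the full elements.
After rescaling, no element within distance $1$ of $h$ is full.
Let $(s_i)_{i\in\NN}$ be isometries in $E$ with orthogonal ranges, and set $h_i:=s_i^*hs_i$.
Given contractions $c_i$ and $N\in\NN$, the element
\[
h':=h-\sum_{i\leq N}s_ic_is_i^*
\]
is not full, and we have $h_i-c_i=s_i^*h's_i\in\Id(h')$ for $i\leq N$.
In a unital \ca, the closure of an increasing union of proper ideals is proper.
It follows that $(h_i)_i$ is essential.
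\end{proof}

%==========================================================================================
\section{Quotients with Hausdorff primitive ideal space}
\label{sec:Hausdorff}

The goal of this section is Proposition~\ref{prp:Hausdorff}, which produces an essential sequence in a quotient with Hausdorff primitive ideal space.
We first replace a positive element by an almost central one with almost the same norm in every representation.

\begin{lma}
\label{prp:envelope}
Let $E$ be a unital \ca, let $a\in E$ be a positive contraction, let $\mathcal{F}\subseteq E$ be finite, and let $\gamma,\delta>0$.
Then there exists a positive contraction $t\in E$ such that:
\begin{enumerate}
\item
$\|[t,x]\|\leq\delta$ for all $x\in\mathcal{F}$;
\item
$a\leq t+\gamma$;
\item
$\|\pi(t)\|\leq\|\pi(a)\|$ for every representation $\pi$ of $E$.
\end{enumerate}
\end{lma}
\begin{proof}
Choose an integer $K\geq 2/\gamma$.
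For $k=1,\ldots,K-1$, set
\[
a_k:=\min\big\{(a-\tfrac{k}{K})_+,\tfrac{1}{K}\big\}.
\]
Then $a\leq\tfrac1K+\sum_k a_k$.
The ideal $\Id(a_k)$ has an approximate unit that is quasicentral for $E$;
see \cite[Theorem~1]{Arv77}.
We may therefore choose a positive contraction $e_k\in\Id(a_k)$ with $\|[e_k,x]\|\leq\delta$ for $x\in\mathcal{F}$ and $\|a_k-e_ka_ke_k\|\leq K^{-2}$.

Set $t:=\tfrac1K\sum_k e_k$.
Then~(1) holds.
We have $a_k\leq\tfrac1K e_k+K^{-2}$, which gives~(2).
Since $\pi(e_k)=0$ unless $\tfrac{k}{K}<\|\pi(a)\|$, we also get~(3).
\end{proof}

\begin{pgr}
\label{pgr:setting}
For the next two lemmas, let $E$ be a unital, properly infinite, weakly purely infinite \ca.
Fix $n$ such that \eqref{eq:wpi} holds in $\Cu(E)$, and fix isometries $s_1,\ldots,s_n\in E$ with orthogonal ranges.
Given $\gamma>0$ and $\lambda\in\RR$, we let $r_\lambda\colon\RR\to[0,1]$ denote the continuous function that is $0$ on $(-\infty,\lambda]$, is $1$ on $[\lambda+\gamma,\infty)$, and is affine in between.
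\end{pgr}

The next result is where weak pure infiniteness enters.
It is important that $\delta$ does not depend on $u$.

\begin{lma}
\label{prp:oneEquation}
Let $h\in E$, $\lambda\in\RR$ and $\gamma>0$.
Then there exists $\delta>0$ with the following property:
If $t\in E$ is a positive contraction with $\|[t,x]\|\leq\delta$ for $x\in\{h,s_1,\ldots,s_n\}$, and if $u$ is a positive contraction in
\[
\Id\big((\lambda-t)_+\big)\cap\Id\big((t-\lambda-4\gamma)_+\big),
\]
then there is a contraction $c\in E$ such that $u$ has norm at most $\tfrac12$ modulo $\Id(h-c)$.
\end{lma}
\begin{proof}
Given a positive contraction $t$, set
\[
g_1:=1-r_\lambda(t), \quad
G_1:=1-r_{\lambda+\gamma}(t), \quad
G_2:=r_{\lambda+2\gamma}(t), \andSep
g_2:=r_{\lambda+3\gamma}(t).
\]
Then $G_1g_1=g_1$, $G_2g_2=g_2$ and $G_2G_1=0$.
By polynomial approximation, there is $\delta>0$ such that the commutator assumption implies
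\[
\|G_2hG_1\|\leq\tfrac14, \andSep
\big\|(s_i^*g_k^2s_j)_{i,j}-g_k^2\otimes 1_n\big\|<\tfrac12 \ \text{ for } k=1,2.
\]

Let $t$ and $u$ be as in the statement.
The matrix $(s_i^*g_k^2s_j)_{i,j}$ equals $R^*R$ for the row $R=(g_ks_1,\ldots,g_ks_n)$, and we have $RR^*\leq g_k^2$.
Using~(C2), we get
\[
n\big[(g_k^2-\tfrac12)_+\big]\leq[g_k].
\]
By functional calculus, we have $(\lambda-t)_+\precsim(g_1^2-\tfrac12)_+$ and $(t-\lambda-4\gamma)_+\precsim(g_2^2-\tfrac12)_+$.
With~(C4) and \eqref{eq:wpi}, it follows that
\[
[u]\leq\infty\big[(g_k^2-\tfrac12)_+\big]=n\big[(g_k^2-\tfrac12)_+\big]\leq[g_k]
\]
for $k=1,2$.
By~(C3), there are $v_k\in\overline{g_kE}$ with $v_1^*v_1=v_2^*v_2=(u-\tfrac14)_+$.

Set $c:=v_2v_1^*$.
This is a contraction that satisfies $c=G_2cG_1$ and $c^*c=(v_1v_1^*)^2$.
If $\rho$ denotes the quotient map by $\Id(h-c)$, then
\[
\big\|\rho\big((u-\tfrac14)_+\big)\big\|
=\|\rho(c)\|
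=\|\rho(G_2cG_1)\|
=\|\rho(G_2hG_1)\|
\leq\tfrac14.
\]
Hence, $\|\rho(u)\|\leq\tfrac12$.
\end{proof}

Using finitely many equations, we can now turn an inequality between norm functions into an operator inequality.

\begin{lma}
\label{prp:forceOrder}
Let $\gamma>0$, set $N:=\lceil 1/\gamma\rceil+1$, and let $h_1,\ldots,h_N\in E$.
Then there exists $\delta>0$ with the following property:
Let $t,t'\in E$ be positive contractions such that
\begin{enumerate}
\item
$\|[t,x]\|\leq\delta$ for $x\in\{t',h_1,\ldots,h_N,s_1,\ldots,s_n\}$;
\item
$\|\pi(t')\|\leq\|\pi(t)\|$ for every representation $\pi$ of $E$.
\end{enumerate}
Then there are contractions $c_1,\ldots,c_N\in E$ such that $t'\leq t+8\gamma$ holds modulo the ideal generated by $h_1-c_1,\ldots,h_N-c_N$.
\end{lma}
\begin{proof}
For positive contractions $t,t'$ in any unital \ca{} and $j=1,\ldots,N$, set
\[
u_j:=\big(1-r_{(j-1)\gamma}(t)\big)\,r_{(j+4)\gamma}(t')\,\big(1-r_{(j-1)\gamma}(t)\big).
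\]

\emph{Claim: There is $\delta_0>0$, depending only on $\gamma$, such that $\|[t,t']\|\leq\delta_0$ and $\max_j\|u_j\|\leq\tfrac12$ imply $t'\leq t+8\gamma$.}

If not, we take a sequence of counterexamples whose commutators tend to zero, and we pass to the product of the algebras modulo their direct sum.
This gives commuting $t,t'$ with $\max_j\|u_j\|\leq\tfrac12$ whose joint spectrum contains a point $(\alpha,\beta)$ with $\beta\geq\alpha+8\gamma$.
For $j:=\lceil\alpha/\gamma\rceil+1$, we have $\alpha\leq(j-1)\gamma$ and $\beta\geq(j+5)\gamma$.
Then $u_j$ takes the value $1$ at $(\alpha,\beta)$.
This contradiction proves the claim.

Let $\delta_j$ be given by Lemma~\ref{prp:oneEquation} for $h_j$, $\lambda=j\gamma$ and $\gamma$.
Set $\delta:=\min\{\delta_0,\ldots,\delta_N\}$, and let $t,t'\in E$ satisfy~(1) and~(2).
The function $1-r_{(j-1)\gamma}$ vanishes on $[j\gamma,\infty)$, and so $u_j\in\Id((j\gamma-t)_+)$.
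Modulo $\Id((t-(j+4)\gamma)_+)$, the norm of $t$ is at most $(j+4)\gamma$.
By~(2), the same holds for $t'$, so that $u_j$ belongs to this ideal as well.
We obtain contractions $c_j$ such that $u_j$ has norm at most $\tfrac12$ modulo $\Id(h_j-c_j)$.
Now apply the claim in the quotient by the sum of these ideals.
\end{proof}

\begin{prp}
\label{prp:Hausdorff}
Let $E$ be a separable, unital, properly infinite, weakly purely infinite \ca{} that contains an essential sequence.
Then $E$ has a quotient that contains an essential sequence and has Hausdorff primitive ideal space.
\end{prp}
\begin{proof}
Fix $n$ and $s_1,\ldots,s_n$ as in Paragraph~\ref{pgr:setting}, and let $(h_i)_{i\in\NN}$ be essential.
Let $(x_k)_{k\geq 1}$ be dense in $E$.
Let $(a_l)_{l\geq 1}$ be a sequence of positive contractions, every tail of which is dense in the set of positive contractions of $E$.

For $k,l\geq 1$, set $\gamma_{l,k}:=2^{-l-k}$.
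Choose pairwise disjoint sets $\Lambda_{l,k}\subseteq\NN$ of cardinality $2^{l+k}+1$ such that the complement $\Lambda$ of their union is infinite.
Let $\delta_{l,k}$ be given by Lemma~\ref{prp:forceOrder} for $\gamma_{l,k}$ and $(h_i)_{i\in\Lambda_{l,k}}$, and set $\delta_{l,0}:=1$.

Fix $l$, and set $t_{l,0}:=a_l$.
Applying Lemma~\ref{prp:envelope} successively for $k=1,2,\ldots$, we obtain positive contractions $t_{l,k}$ such that:
\begin{enumerate}
\item[(a)]
$\|[t_{l,k},x]\|\leq\min\{\delta_{l,k-1},\delta_{l,k},\tfrac1k\}$ whenever $x$ is one of $t_{l,k-1}$, $s_1,\ldots,s_n$, $x_1,\ldots,x_k$, or $h_i$ with $i\in\Lambda_{l,k}$;
\item[(b)]
$t_{l,k-1}\leq t_{l,k}+\gamma_{l,k}$;
\item[(c)]
$\|\pi(t_{l,k})\|\leq\|\pi(t_{l,k-1})\|$ for every representation $\pi$.
\end{enumerate}
For each $k\geq 1$, Lemma~\ref{prp:forceOrder} applies to $t=t_{l,k}$ and $t'=t_{l,k+1}$, and it gives contractions $c_i$ for $i\in\Lambda_{l,k}$.

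Let $B$ be the quotient of $E$ by the ideal generated by all $h_i-c_i$ with $i\notin\Lambda$.
Since contractions lift to contractions, the image of $(h_i)_{i\in\Lambda}$ is an essential sequence in $B$.
In particular, $B\neq 0$.

From now on, we work in $B$.
By~(b) and the choice of the $c_i$, we have
\[
t_{l,k}-\gamma_{l,k+1}\leq t_{l,k+1}\leq t_{l,k}+8\gamma_{l,k}
\]
for $k\geq 1$.
Hence, $z_l:=\lim_k t_{l,k}$ exists in $B$, and it is central by~(a).
By~(b), we have $a_l\leq z_l+2^{-l}$.
Together with~(c), this shows that
\[
\|z_l+P\|\leq\|a_l+P\|\leq\|z_l+P\|+2^{-l}
\]
for every $P\in\Prim(B)$.

Since $z_l$ is central, the function $P\mapsto\|z_l+P\|$ is continuous on $\Prim(B)$.
Every positive contraction $a\in B$ is the limit of a subsequence of $(a_l)_l$.
Thus, $P\mapsto\|a+P\|$ is a uniform limit of continuous functions, and therefore continuous.
These functions separate the points of $\Prim(B)$, which shows that $\Prim(B)$ is Hausdorff.
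\end{proof}

%==========================================================================================
\section{From weak to ordinary pure infiniteness}
\label{sec:main}

In this section, we derive three consequences of having an essential sequence in a continuous field of simple \ca{s}.
We then obtain Theorem~\ref{thmA} and its corollaries.

\begin{pgr}
\label{pgr:field}
For the next three lemmas, let $B$ be a separable, unital, properly infinite \ca{} such that $X:=\Prim(B)$ is Hausdorff, and let $(h_i)_{i\geq 1}$ be an essential sequence in $B$.
Fix isometries $(s_i)_{i\geq 1}$ in $B$ with orthogonal ranges.

The space $X$ is compact and metrizable, and the quotient $B_x$ at each $x\in X$ is simple.
We write $b(x)$ for the image of $b\in B$ in $B_x$.
The functions $x\mapsto\|b(x)\|$ are continuous, and the Dauns--Hofmann theorem identifies $C(X)$ with the center of $B$;
see \cite[Section~4.4]{Ped79}.
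For self-adjoint $b\in B$, it follows that
\[
\mu(b)(x):=\min\spec(b(x))=\|b\|-\big\|\,\|b\|1-b(x)\big\|
\]
defines an element $\mu(b)\in C(X)\subseteq B$.

Every proper ideal is contained in a primitive one.
Hence, for every sequence $(c_i)_i$ of contractions in $B$, there exists $x\in X$ with $h_i(x)=c_i(x)$ for all $i$.
\end{pgr}

\begin{lma}
\label{prp:twoFull}
There are full elements $b_1,b_2\in B_+$ with $1\not\precsim b_1\oplus b_2$.
In particular, $B$ is not purely infinite.
\end{lma}
\begin{proof}
Set $\kappa_1:=s_1s_1^*$ and $\kappa_2:=s_1s_1^*+2s_2s_2^*+3s_3s_3^*$.
In every fiber, these elements have spectrum $\{0,1\}$ and $\{0,1,2,3\}$, respectively.
For $j=1,2$, set
\[
z_j:=h_jh_j^*, \quad
\mu_j:=\mu(z_j), \andSep
k_j:=z_j-\mu_j\kappa_j.
\]
For $\eta\geq 0$, let $X_\eta$ be the closed set of those $x\in X$ that satisfy
\[
(h_1^*h_1+h_2^*h_2)(x)=1, \andSep
\big\|\big(z_j-\mu_j(1+\kappa_j)\big)(x)\big\|\leq\eta \ \text{ for } j=1,2.
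\]

\emph{Claim: The set $X_0$ is empty.}
Assume that $x\in X_0$.
The elements $z_j(x)$ and $(h_j^*h_j)(x)$ have the same nonzero spectrum.
Thus, the spectrum of $(h_1^*h_1)(x)$ has at most three points, and so does that of $(h_2^*h_2)(x)=1-(h_1^*h_1)(x)$.
This forces $\mu_2(x)=0$, and hence $h_2(x)=0$.
Then $h_1(x)$ is an isometry, and $z_1(x)$ is a nonzero projection.
But the spectrum of $z_1(x)$ is $\{\mu_1(x),2\mu_1(x)\}$, a contradiction.

By compactness, there is $\eta>0$ with $X_\eta=\emptyset$.
Set
\[
b_j:=\big(\mu(k_j)+\eta-k_j\big)_+.
\]
These elements are nonzero in every fiber, and therefore full.
Assume that $1\precsim b_1\oplus b_2$.
By~(C3), there are $v_j\in\overline{b_jB}$ with $v_1^*v_1+v_2^*v_2=1$.
Choose $x\in X$ with $h_j(x)=v_j(x)$ for $j=1,2$.
We show that $x\in X_\eta$, which is the desired contradiction.

We work in $B_x$ and omit $x$ from the notation.
We have $h_1^*h_1+h_2^*h_2=1$, and $z_j$ lies in the hereditary sub-\ca{} generated by $b_j$.
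If $\mu_j=0$, then $b_j=(\eta-z_j)_+$.
In this case, $z_j$ is orthogonal to $(z_j-\eta)_+$, and so $\|z_j\|\leq\eta$.
If $\mu_j>0$, then $z_j$ is invertible, and hence so is $b_j$.
With $\nu:=\mu(k_j)$, we then have $\nu\leq k_j\leq\nu+\eta$, that is,
\[
\mu_j\kappa_j+\nu\leq z_j\leq\mu_j\kappa_j+\nu+\eta.
\]
Comparing the minima of the spectra, we get $\nu\leq\mu_j\leq\nu+\eta$.
In both cases, it follows that $\|z_j-\mu_j(1+\kappa_j)\|\leq\eta$.

Finally, if $B$ were purely infinite, then we would have $[1]\leq\infty[b_1]=[b_1]$.
\end{proof}

A compact, metrizable space $X$ is \emph{strongly infinite-dimensional} if there are pairs $(F_i^-,F_i^+)$ of disjoint, closed subsets, for $i\geq 1$, such that any continuous functions $\varphi_i\colon X\to[-1,1]$ with $\varphi_i=\pm 1$ on $F_i^\pm$ have a common zero.
The Hilbert cube has this property.
A compactum that is a countable union of finite-dimensional subspaces does not;
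see \cite[Chapter~6]{Eng95}.

\begin{lma}
\label{prp:SID}
The space $X$ is strongly infinite-dimensional.
\end{lma}
\begin{proof}
Set $f_i:=\mu(\tfrac12(h_i+h_i^*))$, and let $F_i^-:=\{f_i\leq-\tfrac12\}$ and $F_i^+:=\{f_i\geq\tfrac12\}$.
Given functions $\varphi_i$ as above, set
\[
c_i:=\max\big\{-\tfrac12,\min\{f_i,\tfrac12\}\big\}-\tfrac12\varphi_i.
\]
These are self-adjoint contractions in $C(X)\subseteq B$.
Choose $x$ with $h_i(x)=c_i(x)$ for all $i$.
Then $f_i(x)=c_i(x)$.
Since $c_i$ vanishes on $F_i^-\cup F_i^+$, we have $|f_i(x)|<\tfrac12$, and it follows that $\varphi_i(x)=0$.
\end{proof}

A separable \ca{} is an \emph{MF-algebra} if it embeds into a norm ultraproduct of matrix algebras;
see \cite{BK97}.
This includes all separable, residually finite-dimensional \ca{s}.

\begin{lma}
\label{prp:universal}
Every separable MF-algebra embeds into $B_x$ for some $x\in X$.
\end{lma}
\begin{proof}
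Let $\omega$ be a free ultrafilter on $\NN$, and let $C\subseteq\prod_\omega M_{k(l)}$ be generated by contractions $d_1,d_2,\ldots$.
Represent $d_i$ by a sequence of contractions $d_{i,l}\in M_{k(l)}$.
The matrix units $s_as_b^*$ define ${}^*$-homomorphisms $\iota_l\colon M_{k(l)}\to B$ that are isometric in every fiber.
For each $l$, choose $x_l\in X$ with
\[
h_i(x_l)=\iota_l(d_{i,l})(x_l)
\]
for all $i$.
Set $x:=\lim_{l\to\omega}x_l$.
For every noncommutative ${}^*$-polynomial $w$ without constant term, continuity of the norm gives
\begin{align*}
\|w(h_1,h_2,\ldots)(x)\|
&=\lim_{l\to\omega}\|w(h_1,h_2,\ldots)(x_l)\| \\
&=\lim_{l\to\omega}\|w(d_{1,l},d_{2,l},\ldots)\|
=\|w(d_1,d_2,\ldots)\|.
\end{align*}
Thus, $d_i\mapsto h_i(x)$ defines an embedding of $C$ into $B_x$.
\end{proof}

We can now prove the main result.

\begin{thm}
\label{prp:main}
Let $A$ be a separable, weakly purely infinite \ca{} that is not purely infinite.
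Then some hereditary sub-\ca{} $D\subseteq A$ has a unital quotient $B$ with the following properties:
\begin{enumerate}
\item
$\Prim(B)$ is Hausdorff;
\item
$B$ contains full, positive elements $b_1,b_2$ with $1\not\precsim b_1\oplus b_2$, and in particular $B$ is not purely infinite;
\item
$\Prim(B)$ is strongly infinite-dimensional;
\item
every separable MF-algebra embeds into some simple quotient of $B$.
\end{enumerate}
\end{thm}
\begin{proof}
By Proposition~\ref{prp:existsEssential}, some hereditary sub-\ca{} $D$ has a unital, properly infinite quotient $E$ with an essential sequence.
Since $E$ is weakly purely infinite, Proposition~\ref{prp:Hausdorff} gives a quotient $B$ of $E$ as in Paragraph~\ref{pgr:field}.
Now apply Lemmas~\ref{prp:twoFull}, \ref{prp:SID} and~\ref{prp:universal}.
\end{proof}

\begin{cor}
\label{prp:criteria}
A separable, weakly purely infinite \ca{} $A$ is purely infinite as soon as one of the following holds:
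\begin{enumerate}
\item
every simple ideal-quotient of $A$ is exact;
\item
up to stable isomorphism, $A$ has at most countably many simple ideal-quotients;
\item
no locally closed, compact, Hausdorff subset of $\Prim(A)$ is strongly infinite-dimensional;
\item
$A$ has $1$-comparison.
\end{enumerate}
\end{cor}
\begin{proof}
Assume that $A$ is not purely infinite, and let $D$ and $B$ be given by Theorem~\ref{prp:main}.
We show that all four conditions fail.

A simple quotient of $B$ is a hereditary sub-\ca{} of a quotient of $A$, and the ideal that it generates there is simple.
Hence, every separable MF-algebra embeds into a simple ideal-quotient of $A$.

The full group \ca{} of the free group on two generators is residually finite-dimensional by \cite{Cho80}, and it is not exact by \cite{Was76}.
Since exactness passes to sub-\ca{s}, (1) fails.

By a theorem of Junge and Pisier, \cite{JP95}, the space of three-dimensional operator spaces is nonseparable for the completely bounded Banach--Mazur distance.
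The three-dimensional subspaces of a separable \ca{} form a separable subset of this space, as one sees by perturbing bases.
On the other hand, every three-dimensional operator space embeds completely isometrically into a countable product of matrix algebras, where it generates a separable MF-algebra.
It therefore embeds into a simple ideal-quotient of $A$.
Thus, there is no countable family of separable \ca{s} $C_j$ such that every simple ideal-quotient embeds into some $C_j\otimes\Cpct$, and~(2) fails.

The space $\Prim(B)$ is a closed subset of $\Prim(D)$, which is homeomorphic to an open subset of $\Prim(A)$.
Thus, (3) fails.

Finally, lift $b_1,b_2$ to $d_1,d_2\in D_+$.
Since $b_1$ and $b_2$ are full, the intersection of the ideals of $D$ generated by $d_1$ and by $d_2$ maps onto $B$.
Choose a positive lift $e$ of $1\in B$ in this intersection.
By \eqref{eq:wpi}, we have $[e]<_s[d_j]$ for $j=1,2$.
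If $A$ had $1$-comparison, then $e\precsim d_1\oplus d_2$ would hold over $A$, and hence over $D$.
This would give $1\precsim b_1\oplus b_2$.
Thus, (4) fails.
\end{proof}

\begin{rmk}
\label{rmk:nonexact}
Condition~(1) does not imply that $A$ is exact.
R{\o}rdam, \cite{Ror04}, constructed a separable, nuclear \ca{} $R$ whose ideal lattice is the interval $[0,1]$, so that $\Prim(R)$ has no locally closed points.
If $C$ is separable and not exact, then $R\otimes C$ is not exact.
Its primitive ideal space is $\Prim(R)\times\Prim(C)$, and so it has no nonzero, simple ideal-quotients at all.
\end{rmk}

\begin{cor}
\label{prp:reduction}
The following are equivalent:
\begin{enumerate}
\item
every weakly purely infinite \ca{} is purely infinite;
\item
every separable, unital, weakly purely infinite \ca{} with Hausdorff primitive ideal space is purely infinite.
\end{enumerate}
\end{cor}
\begin{proof}
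Only one implication needs a proof.
Let $A$ be a \ca{} in which all $n$-fold direct sums of a positive element with itself are properly infinite, and assume that $b\in A_+$ is not properly infinite.
Construct separable sub-\ca{s} $C^*(b)=A_1\subseteq A_2\subseteq\cdots$ of $A$ such that $2n[(a-\varepsilon)_+]\leq n[(a-\varepsilon)_+]$ holds in $\Cu(A_{k+1})$ for all rational $\varepsilon>0$ and all $a$ in a countable, dense subset of $(A_k)_+$.
Let $A_\infty$ be the closure of their union.

Given $c\in(A_\infty)_+$ and a rational $\varepsilon>0$, choose one of these elements $a$ with $\|a-c\|<\varepsilon$.
Then $(c-2\varepsilon)_+\precsim(a-\varepsilon)_+\precsim c$ by~(C2), and so $2n[(c-2\varepsilon)_+]\leq n[c]$ in $\Cu(A_\infty)$.
Thus, $A_\infty$ is weakly purely infinite.
It is not purely infinite, since it contains $b$.
Now Theorem~\ref{prp:main} shows that~(2) fails.
\end{proof}

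By Propositions~\ref{prp:existsEssential} and~\ref{prp:Hausdorff} and Lemma~\ref{prp:twoFull}, the question of Kirchberg and R{\o}rdam has a negative answer if and only if an algebra as in the next problem exists.

\begin{pbm}
Decide whether there is a separable, unital, properly infinite, weakly purely infinite \ca{} with Hausdorff primitive ideal space that contains an essential sequence.
\end{pbm}

\end{document}
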